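\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\Lie}{\mathcal L}
\newcommand{\q}{\mathfrak q}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ud}{\underline d}

\begin{document}

\title{The Nonlinear Stability of Minkowski Spacetime in Ghost-Free Massive Gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the vacuum equations of de Rham--Gabadadze--Tolley massive gravity in $1+3$ dimensions with a flat reference metric. We allow all coupling constants for which Minkowski spacetime is a solution and the graviton has positive squared mass. We prove that Minkowski spacetime is globally nonlinearly stable in each of these theories: small, rapidly decaying data, with no symmetry, give rise to geodesically complete solutions that decay at the Klein--Gordon rate and scatter to solutions of the Fierz--Pauli equations. The proof treats the tetrad, the connection and the curvature as field strengths that obey an algebraic constitutive relation, as in Speck's work on nonlinear electromagnetism. An identity special to the ghost-free potential gives this system a positive canonical stress. The stress yields a symmetric hyperbolic reduction and energy estimates that are uniform in time.
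\end{abstract}

\maketitle

\section{Introduction}

The theory of de Rham, Gabadadze and Tolley (dRGT) \cite{dRGT} is the nonlinear completion of the Fierz--Pauli theory of a massive graviton \cite{FP} that avoids the Boulware--Deser ghost \cite{BD,HR}. Its unknown is a Lorentzian metric $g$ on $\R^{1+3}$, which is coupled to the fixed Minkowski metric $\eta$ through the action
\begin{equation}\label{E:action}
\int\Big\{\mathrm{Scal}(g)+\sum_{n=0}^3 n!\,(4-n)!\,b_n\,s_n\big(\sqrt{g^{-1}\eta}\big)\Big\}\,\vol_g .
\end{equation}
Here $s_n$ is the $n$th elementary symmetric polynomial of the eigenvalues. We assume only that the constants $b_n$ satisfy
\begin{equation}\label{E:parameters}
4b_0+3b_1+2b_2+b_3=0,\qquad m^2:=12b_0+6b_1+2b_2>0 .
\end{equation}
The first condition makes $g=\eta$ a solution, and $m$ is the mass of the graviton.

We use the tetrad form of the theory \cite{HiR,DMZ,DSWZ}. Let $f^a=dx^a$. A metric near $\eta$ can be written uniquely as $g=\eta_{ab}\,e^a\otimes e^b$, where $e_a=f_a+h_{ab}f^b$ and $h_{ab}$ is small and symmetric. Let $\omega^{ab}$ and $R^{ab}$ be the Levi-Civita connection and curvature forms of $e$. With wedge products understood, the equations are
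\begin{subequations}\label{E:dRGT}
\begin{align}
S&:=e_af^a=0,\\
G_a&:=\epsilon_{abcd}\big(e^bR^{cd}+4b_0e^be^ce^d+3b_1e^be^cf^d+2b_2e^bf^cf^d+b_3f^bf^cf^d\big)=0 .
\end{align}
\end{subequations}
Their linearization at $e=f$ is equivalent to the Fierz--Pauli system
\begin{equation}\label{E:FP}
(\Box-m^2)h_{ab}=0,\qquad \partial^ah_{ab}=0,\qquad h^a{}_a=0,\qquad h_{ab}=h_{ba}.
\end{equation}
The following is an informal version of Theorem \ref{T:main}, which is stated in Section \ref{S:global}.

\begin{quote}
\textbf{Main Results.} Under \eqref{E:parameters}, the solution $g=\eta$ of \eqref{E:dRGT} is globally nonlinearly stable. Every sufficiently small Schwartz perturbation of the trivial data has a geodesically complete development on all of $\R^{1+3}$. The metric perturbation, the connection and the curvature decay like $(1+|t|+|x|)^{-3/2}$, and the perturbation converges to solutions of \eqref{E:FP} as $t\to\pm\infty$.
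\end{quote}

An \emph{initial data set} consists of one-forms $e^a$ and $\omega^{ab}=-\omega^{ba}$ on $\Sigma_0=\{t=0\}$. With $\ud$ the exterior derivative of $\Sigma_0$ and $R=\ud\omega+\omega\omega$, they must satisfy the constraints
\begin{equation}\label{E:constraints}
\ud e^a+\omega^{ab}e_b=0,\qquad S=0,\qquad M(\omega)=0,\qquad G_a=0\qquad\text{as forms on }\Sigma_0,
\end{equation}
where
\begin{equation}\label{E:Mdef}
M(\Omega):=\epsilon_{abcd}\big(\tfrac32b_1e^ae^b+2b_2e^af^b+\tfrac32b_3f^af^b\big)\Omega^{cd}.
\end{equation}
Every solution of \eqref{E:dRGT} induces such data. We call the data \emph{Schwartz} if $e-f$ and $\omega$ are Schwartz, and we measure them by
\begin{equation}\label{E:size}
\varepsilon:=\big\|\langle x\rangle^{20}(e-f,\omega,R)\big\|_{H^{20}(\R^3)} .
\end{equation}
The number $20$ is not optimized. Proposition \ref{P:data} shows that every Schwartz solution of the linearized constraints is tangent to a curve of such data, so all five polarizations are covered.

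\begin{remark}
The smallness threshold for $\varepsilon$ depends on the $b_n$. We make no claim about the limit $m\to0$, about coupling to matter, or about a dynamical reference metric.
\end{remark}

\subsection{Comparison with previous work}

\subsubsection{Stability with a massless graviton}
For the Einstein equations, the stability of Minkowski spacetime is due to Christodoulou and Klainerman \cite{CK}, and Lindblad and Rodnianski \cite{LR} gave a proof in wave coordinates. Speck \cite{Sp} included nonlinear electromagnetic fields. LeFloch and Ma \cite{LM} and Ionescu and Pausader \cite{IP} included a massive scalar field. These proofs all choose a gauge in order to obtain hyperbolic equations. The reference metric in \eqref{E:action} removes that freedom.

\subsubsection{Massive gravity}
Hassan and Rosen \cite{HR} established the constraints that remove the ghost. Covariant versions were found by Deffayet, Mourad and Zahariade \cite{DMZ} and, for all parameters, by Deser, Sandora, Waldron and Zahariade \cite{DSWZ}. We take from \cite{DSWZ} the constraints denoted $S'$, $V$ and $C$ below, and the use of the curvature as an independent variable. Characteristics are studied in \cite{IO,DSWZ,dRKTW2}.

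A dynamical formulation for the first two mass terms was given by de Rham, Ko\.zuszek, Tolley and Wiseman \cite{dRKTW}. For the minimal mass term, Ko\.zuszek and Wiseman \cite{KW} found a first-order system that is strongly hyperbolic at the Minkowski solution. They verified the pointwise hyperbolicity condition at generic nearby points and directions, and conjectured it in a full neighborhood. Our reduced system is different from theirs.

The stability of the vacuum was investigated by Volkov \cite{Vo}. He found spherically symmetric solutions of the constraints with negative energy, but found positive energy in all of his regular, asymptotically flat examples, and took this as evidence of stability. We know of no earlier global existence theorem for general small data in any dRGT model.

\subsection{Discussion of the analysis}

\subsubsection{Field strengths}
Quasilinear Klein--Gordon equations in three space dimensions have global small solutions \cite{Kl,Sh}. The difficulty is that one reaches \eqref{E:FP} only by differentiating the field equations, and at the nonlinear level this produces terms with too many derivatives. Speck met a related difficulty in \cite{Sp}: no suitable hyperbolic equation for the electromagnetic potential was available. He worked instead with the closed two-form of field strengths, commuted with Lie derivatives, and obtained energies from Christodoulou's canonical stress \cite{Ch}.

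We apply this idea to the gravitational field itself. The tetrad, the connection and the curvature are all closed up to undifferentiated terms, and we estimate all three at the same level of regularity. The field equations and their consequences then become an algebraic constitutive relation, which confines the $76$ components to a $35$-dimensional manifold.

\subsubsection{The canonical stress}
A canonical stress requires the linearized constitutive relation to be symmetric. We derive the symmetry from the polynomial identity \eqref{E:master}. This is an identity between six-forms, so it says nothing when evaluated on spacetime, but its second variation is a nontrivial identity between four-forms. At the vacuum, the resulting energy is the sum of a scalar field energy, a Maxwell energy and a Bel--Robinson energy, and all three are positive when $m^2>0$. It leads to a symmetric hyperbolic system, in the spirit of Friedrich's reductions of the Einstein equations \cite{Fr}.

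\subsubsection{The mass terms}
The canonical stress accounts only for principal terms. Its divergence contains quadratic terms whose coefficients are not small, and these could cause exponential growth. We combine the energies of a field and of its first derivatives with the weights of the Klein--Gordon energy. The quadratic terms then cancel up to the linearized constraints, which the solution satisfies up to quadratic errors. Decay follows from the Klein--Gordon equation, and in this step the loss of derivatives is harmless.

\subsection{Outline of the article}
\begin{itemize}
\item Section \ref{S:notation} fixes notation.
\item Section \ref{S:system} rewrites \eqref{E:dRGT} in terms of field strengths.
\item Section \ref{S:ivp} analyzes the constraints and constructs data.
\item Section \ref{S:stress} constructs the canonical stress.
\item Section \ref{S:local} introduces the reduced equations and propagates the constraints.
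\item Sections \ref{S:energy} and \ref{S:decay} prove the energy and decay estimates.
\item Section \ref{S:global} states and proves the stability theorem.
\item Appendix \ref{A:tools} states the three analytic results that we quote.
\end{itemize}

\section{Notation}\label{S:notation}

\subsection{Indices and forms}
The indices $a,b,c,d,p,q,r,\mu,\nu$ run from $0$ to $3$ and are moved with $\eta=\mathrm{diag}(-1,1,1,1)$. The indices $i,j$ run from $1$ to $3$. We set $t=x^0$, $\Box=\eta^{ab}\partial_a\partial_b$, $\epsilon_{0123}=1$ and $\vol=f^0f^1f^2f^3$. Thus $\epsilon_{abcd}f^pf^qf^rf^\mu=\delta^{pqr\mu}_{abcd}\vol$, with the generalized Kronecker symbol. The Hodge operator is defined by $\Phi\,{*\Psi}=\langle\Phi,\Psi\rangle_\eta\vol$.

Brackets denote contraction with $\epsilon$, as in
\[
[e,e,e,f]=\epsilon_{abcd}e^ae^be^cf^d,\qquad [e,e,R]=\epsilon_{abcd}e^ae^bR^{cd}.
\]
They are symmetric in their vector-valued arguments of odd degree. We use matrix notation, as in $(\omega e)^a=\omega^{ab}e_b$.

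We write $\iota_t$ for contraction with $\partial_t$ and $\Phi_\Sigma$ for the pullback of $\Phi$ to a slice $\{t=\mathrm{const}\}$, so that $\Phi=\Phi_\Sigma+dt\,\iota_t\Phi$. A frequency $\xi\in\R^3$ is identified with the one-form $\xi_if^i$.

\subsection{Derivatives and norms}
The symbol $\partial$ stands for all four coordinate derivatives. The letter $Z$ ranges over the ten generators of the Poincar\'e group. The Lie derivative $\Lie_Z$ acts on Lorentz indices as well as form indices. Thus $\Lie_Zf=0$, and on components $\Lie_Z$ is $Z$ plus a constant matrix. For a string $I$ of generators, $y_I=\Lie^Iy$ is the iterated Lie derivative of $y$.

We write $|\cdot|$ for the Euclidean norm of components, $\|\cdot\|$ for the norm of $L^2(\R^3)$, and $H^\infty=\bigcap_sH^s(\R^3)$. Implicit constants may depend on the $b_n$.

\section{The dRGT System in Terms of Field Strengths}\label{S:system}

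We first prove the algebraic identities on which the argument rests. We then describe the constitutive relation and the linearized equations.

\subsection{Algebraic identities}
Let $\mathfrak A$ be the free graded-commutative algebra generated by symbols $f^a$, $e^a$, $\omega^{ab}=-\omega^{ba}$ of degree one and $R^{ab}=-R^{ba}$ of degree two. Elements of degree greater than four are \emph{not} set to zero. Define an odd derivation $Q$ by Cartan's structure equations:
\[
Qf=0,\qquad Qe=-\omega e,\qquad Q\omega=R-\omega\omega,\qquad QR=R\omega-\omega R .
\]
Let $D_a$ be the left derivative with respect to $e^a$, and put $B=Re$. By checking on generators, we find
\begin{equation}\label{E:Qrelations}
Q^2=-B^aD_a,\qquad QD_a+D_aQ=\omega^b{}_aD_b .
\end{equation}
The Lagrangian of \eqref{E:action} is
\[
L=\tfrac12[e,e,R]+\mathcal U,\qquad \mathcal U=b_0[e,e,e,e]+b_1[e,e,e,f]+b_2[e,e,f,f]+b_3[e,f,f,f],
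\]
and $G_a=D_aL$. We define
\[
S'=QS,\qquad V=M(\omega),\qquad C=QV,\qquad \K=(S,S',V,C,B,G).
\]

\begin{lemma}\label{L:identities}\textbf{(Identities)}
Let $\Omega$ be a constant antisymmetric matrix. In $\mathfrak A$ we have
\begin{align}
(\Omega e)^aG_a&=S\,M(\Omega)-[B,e,\Omega],\label{E:lorentz}\\
QG_a&=\omega^b{}_aG_b+f_aV+S\,D_aV,\label{E:bianchi}\\
B^aG_a&=S'V+SC.\label{E:master}
\end{align}
Moreover, $Q$ preserves the ideal generated by the components of $\K$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{E:potential}
(\Omega e)^aD_a\mathcal U=S\,M(\Omega).
\end{equation}
Both sides are linear in $(b_0,\dots,b_3)$. It therefore suffices to treat $(b_0,\dots,b_3)=(1,4\lambda,6\lambda^2,4\lambda^3)$ for all real $\lambda$. With $z=e+\lambda f$, we then have $\mathcal U=[z,z,z,z]-\lambda^4[f,f,f,f]$ and $M(\Omega)=6\lambda[z,z,\Omega]$. Multiply the identity
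\[
\epsilon_{abcd}e_p+\epsilon_{bcdp}e_a+\epsilon_{cdpa}e_b+\epsilon_{dpab}e_c+\epsilon_{pabc}e_d=0
\]
on the right by $\Omega^{ap}z^bz^cz^d$. Each of the first two terms gives $[\Omega e,z,z,z]$. Each of the last three gives $-e_bz^b[z,z,\Omega]=-\lambda S[z,z,\Omega]$. Hence $4[\Omega e,z,z,z]=6\lambda S[z,z,\Omega]$, which is \eqref{E:potential}.

The Lorentz invariance of $\epsilon$ gives
\[
2[\Omega e,e,R]+[e,e,\Omega R-R\Omega]=0,\qquad 2[Re,e,\Omega]+[e,e,R\Omega-\Omega R]=0 .
\]
Adding these and using \eqref{E:potential}, we obtain \eqref{E:lorentz}. The same invariance gives $Q[e,e,R]=0$, while \eqref{E:potential} gives $Q\mathcal U=-(\omega e)^aD_a\mathcal U=-SV$. Thus
\[
QL=-SV .
\]
Applying $D_a$ and $Q$ to this equation and using \eqref{E:Qrelations}, we obtain \eqref{E:bianchi} and \eqref{E:master} respectively. The last assertion follows from \eqref{E:bianchi} and the relations $QS'=-B^af_a$, $QC=-B^aD_aV$ and $QB=-\omega B$.
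\end{proof}

By \eqref{E:lorentz}, if $S=B=0$ then the tensor dual to $G_a$ is symmetric in the frame $e$. Thus $G_a=0$ amounts to ten equations, which are the Euler--Lagrange equations of \eqref{E:action}.

\subsection{The constitutive relation}
We change generators by setting
\[
h^a=e^a-f^a,\qquad W^{ab}=R^{ab}+\tfrac{m^2}2(h^af^b-h^bf^a),\qquad U=(h,\omega,W).
\]
At a point of spacetime, an array of forms $U$ has $16+24+36=76$ components. Each $P\in\mathfrak A$ can be evaluated on it to give a form $P(U)$. The vacuum is $U=0$.

Let $u$ be an array of forms whose degrees differ from those of $U$ by a common integer. Using left derivatives with $f$ held fixed, we write
\[
P[u]=\sum_{\mathsf A}u^{\mathsf A}\,\frac{\partial P}{\partial U^{\mathsf A}}(U).
\]
If the degrees agree, this is the differential $P'(U)u$. For every field $U$, the Leibniz rule gives
\begin{equation}\label{E:chain}
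d\big(P(U)\big)=(QP)(U)+P[dU-QU].
\end{equation}

\begin{lemma}\label{L:firstorder}\textbf{(The first-order system)}
For small $h$, the system \eqref{E:dRGT} is equivalent to
\begin{equation}\label{E:full}
dU=QU,\qquad \K(U)=0 .
\end{equation}
\end{lemma}

\begin{proof}
The equation $dU=QU$ says that $\omega$ is torsion-free and that $R$ is its curvature. Hence \eqref{E:full} implies \eqref{E:dRGT}. Conversely, assume $dU=QU$ and $S=G=0$. Then $B=-d^2e=0$ and $S'=dS=0$. By \eqref{E:bianchi}, $f_aV=0$ for all $a$, so that $V=0$ and $C=dV=0$.
\end{proof}

The linearization is diagonalized by the combinations
\[
\widetilde B^a=B^a+\tfrac{m^2}2f^aS,\qquad \widetilde C=C+\tfrac{m^2}2f^aG_a .
\]
In terms of them, \eqref{E:master} reads
\begin{equation}\label{E:master2}
\widetilde B^aG_a-S'V-S\widetilde C=0 .
\end{equation}
By \eqref{E:parameters}, $3b_1+4b_2+3b_3=-m^2$. Using also $f^bf_b=0$, we find that, up to terms of second order in $U$,
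\begin{equation}\label{E:linearK}
\begin{aligned}
S&=h_af^a, & \widetilde C&\simeq\tfrac{m^4}2[h,f,f,f],\\
S'&\simeq\omega_{ab}f^af^b, & V&\simeq-\tfrac{m^2}2[f,f,\omega],\\
\widetilde B^a&\simeq W^{ab}f_b, & G_a&\simeq\epsilon_{abcd}f^bW^{cd}.
\end{aligned}
\end{equation}
Hence $\V:=\ker\K'(0)$ consists of the arrays in which $h$ is symmetric and trace-free, $\omega$ has vanishing trace and vanishing totally antisymmetric part, and $W$ is a Ricci-flat algebraic curvature tensor. Its dimension is $9+16+10=35$.

\begin{lemma}\label{L:manifold}\textbf{(The constitutive manifold)}
Near the origin, $\M:=\{\K=0\}\subset\R^{76}$ is a smooth manifold with $T_0\M=\V$.
\end{lemma}

\begin{proof}
By \eqref{E:lorentz}, six components of $G$ can be discarded, both in $\K=0$ and in its linearization. There remain $6+4+4+1+16+10=41$ equations. Their linearization has a kernel of dimension $35=76-41$, so the implicit function theorem applies.
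\end{proof}

The subspace $\V$ is invariant under the connected Lorentz group. By complete reducibility it has an invariant complement. Let $y\in\V$ be the projection of $U$ along this complement. After shrinking $\M$, we have
\[
\M=\{U(y)=y+\psi(y):\ y\in\V,\ |y|<r_0\},\qquad \psi(y)=O(|y|^2).
\]
We will decrease $r_0$ finitely many times below.

\subsection{The linearized equations}
Let $\Lambda U$ be the linear part of $QU$:
\[
\Lambda h=-\omega f,\qquad \Lambda\omega^{ab}=W^{ab}-\tfrac{m^2}2(h^af^b-h^bf^a),\qquad \Lambda W^{ab}=\tfrac{m^2}2\big((\Lambda h^a)f^b-(\Lambda h^b)f^a\big).
\]

\begin{lemma}\label{L:linear}\textbf{(Relation to the Fierz--Pauli system)}
The $\V$-valued solutions $v=(h,\omega,W)$ of $dv=\Lambda v$ are exactly the fields for which $h$ solves \eqref{E:FP} and
\begin{equation}\label{E:prolong}
\omega_{ab}=(\partial_bh_{ac}-\partial_ah_{bc})f^c,\qquad W^{ab}=d\omega^{ab}+\tfrac{m^2}2(h^af^b-h^bf^a).
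\end{equation}
Moreover, there is a constant-coefficient operator $\mathsf P(\partial)$ of order at most three such that every smooth $\V$-valued $v$ satisfies $(\Box-m^2)v=\mathsf P(\partial)(dv-\Lambda v)$.
\end{lemma}

\begin{proof}
The map $\omega\mapsto\omega f$ is invertible. Hence, for symmetric $h$, the first two components of $dv=\Lambda v$ are equivalent to \eqref{E:prolong}, and they imply the third. Let $h$ be symmetric and trace-free, and assume \eqref{E:prolong}. Then $\omega$ has no totally antisymmetric part, $W$ is an algebraic curvature tensor, and the trace of $\omega$ is $-\partial^ah_{ab}$. If this trace vanishes, the Ricci tensor of $W$ is $-(\Box-m^2)h$. This proves the first assertion.

For general $v$, put $\varrho=dv-\Lambda v$ and repeat the computation. The formula for $\omega$ and the equation $\partial^ah_{ab}=0$ hold up to linear combinations of components of $\varrho$. The formula for $W$ and the equation $(\Box-m^2)h=0$ hold up to linear combinations of $\varrho$ and $\partial\varrho$. Now apply $\Box-m^2$ to the formulas for $\omega$ and $W$.
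\end{proof}

If $U=U(y)$ solves \eqref{E:full}, then
\begin{equation}\label{E:yfirst}
dy-\Lambda y=\big(QU(y)-\Lambda y\big)-d\psi(y),
\end{equation}
where $QU(y)-\Lambda y$ and $\psi(y)$ vanish to second order at $y=0$. By Lemma \ref{L:linear}, there are smooth functions $N_\beta(y)=O(|y|^2)$ such that
\begin{equation}\label{E:KG}
(\Box-m^2)y=\sum_{|\beta|\le4}\partial^\beta\big(N_\beta(y)\big).
\end{equation}

\section{The Initial Value Problem}\label{S:ivp}

Here we show that the linearized constraints have constant rank, including at infinite frequency. We deduce that the data determine $U$ along $\Sigma_0$, and we construct data.

\subsection{The linearized constraints}
The pullback $\alpha=U_\Sigma$ has $12+18+18=48$ components. The pullback $\K_\Sigma$ of $\K$ depends only on $\alpha$. Since $C$ is a four-form, $\K_\Sigma$ has $3+1+1+4+4=13$ components. For a unit vector $n=(n_0,\vec n)\in\R^4$ with $n_0\ge0$, define a linear map on $\mathbb C^{48}$ by
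\[
\mathsf a_n\alpha=\big(\K_\Sigma'(0)\alpha,\ i\vec n\wedge\alpha-n_0\Lambda\alpha\big).
\]
The frequency $\xi$ corresponds to $n(\xi)=(1,\xi)/\langle\xi\rangle$. A \emph{plane wave} is a solution $e^{i\xi\cdot x}\hat v(t)$ of $dv=\Lambda v$ with values in $\V\otimes\mathbb C$. By Lemma \ref{L:linear}, the plane waves with a given $\xi$ form a space of dimension ten: there are five polarizations for each of the time frequencies $\pm(m^2+|\xi|^2)^{1/2}$.

\begin{lemma}\label{L:rank}\textbf{(Constant rank)}
\begin{enumerate}
\item $\K_\Sigma'(0)$ has rank $13$, and $v\mapsto v_\Sigma$ is an isomorphism from $\V$ onto its kernel.
\item At every frequency $\xi$, the linearization of the $20$ equations \eqref{E:constraints} in the $30$ unknowns $(h,\omega)$ is surjective.
\item $\dim\ker\mathsf a_n=10$ for all $n$. The kernel of $\mathsf a_{n(\xi)}$ consists of the pullbacks $\hat v(0)_\Sigma$ of plane waves.
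\end{enumerate}
\end{lemma}

\begin{proof}
We begin with (3) for $n_0=0$. By rotation we may take $\vec n=f^3$. The arrays with $f^3\wedge\alpha=0$ are
\[
h^a=\chi^af^3,\qquad \omega^{ab}=z^{ab}f^3,\qquad W^{ab}=f^3(w_1^{ab}f^1+w_2^{ab}f^2),
\]
and they have $22$ parameters. By \eqref{E:linearK}, the equation for $S$ gives $\chi^1=\chi^2=0$, the one for $S'$ gives $z^{12}=0$, and the one for $V$ gives $z^{03}=0$. The equations for $\widetilde B$ and $G$ give
\[
w_1^{a2}=w_2^{a1},\qquad \epsilon_{a1cd}w_2^{cd}=\epsilon_{a2cd}w_1^{cd}.
\]
With $i,j\in\{1,2\}$, these say that $w_i^{12}=w_i^{03}=0$ and that the matrices $(w_i^{0j})$ and $(w_i^{3j})$ are symmetric and trace-free. We have found twelve independent conditions, so the kernel has dimension ten.

We next prove (1). The preceding computation shows that the two conditions on $\omega$ and the eight conditions on $W$ are independent. The remaining three conditions are $h_{[ij]}=0$. So the rank is $13$ and the kernel has dimension $35$. It remains to show that $v\mapsto v_\Sigma$ is injective on $\V$. Suppose $v_\Sigma=0$. Then $h_{ai}=0$, so $h=0$ by symmetry and tracelessness. Also $\omega^{ab}=z^{ab}dt$, and the conditions from $S'$ and $V$ give $z^{ij}=0$ and $z^{0i}=0$. Finally $W_{abij}=0$, so only the components $W_{0i0j}$ can survive, and these vanish by Ricci-flatness.

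For (2), prescribe arbitrary right-hand sides. The equation for $S$ determines $h_{[ij]}$. The torsion equations with $a=1,2,3$ determine $\omega^{ij}$ in terms of $h_{ij}$. The equation for $G_0$ then prescribes
\[
(m^2+|\xi|^2)h_{ii}-\xi_i\xi_jh_{ij},
\]
which is a nonzero functional of $h_{(ij)}$. Now write $\omega^{0i}=k_{ij}f^j$. The torsion equation with $a=0$ determines $k_{[ij]}$ in terms of $h^0$. The equations for $V$ and $G_j$ prescribe
\[
k_{ii}\qquad\text{and}\qquad \partial_ik_{ij}-\partial_jk_{ii}-m^2h^0{}_j .
\]
If $\xi\neq0$, we solve these with $h^0=0$ by choosing $k_{(ij)}$. If $\xi=0$, we choose $k_{ii}$ and $h^0$.

Finally, let $n=n(\xi)$. An element of $\ker\mathsf a_n$ is determined by $(h,\omega)$, which solves the linearization of \eqref{E:constraints}. By (2), $\dim\ker\mathsf a_n\le10$. Each plane wave gives an element $\hat v(0)_\Sigma$ of the kernel. This map is injective, because by (1) the $dt$-components of $dv=\Lambda v$ form a linear ordinary differential equation for $\hat v_\Sigma$. This completes the proof of (3).
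\end{proof}

The hemisphere $\{n_0\ge0\}$ is compact. By (3), the nonzero eigenvalues of $\mathsf a_n^*\mathsf a_n$ are therefore bounded away from zero, and the orthogonal projection $\Pi_n$ onto $\ker\mathsf a_n$ is smooth in $n$. So is the pseudo-inverse $\mathsf a_n^+=(\mathsf a_n^*\mathsf a_n+\Pi_n)^{-1}\mathsf a_n^*$. Let $K_\xi\subset\V\otimes\mathbb C$ be the space of initial values of plane waves. The boundedness of $\mathsf a_n^+$ gives, uniformly in $\xi$,
\begin{equation}\label{E:distance}
\langle\xi\rangle\,\mathrm{dist}(v,K_\xi)\lesssim\big|(i\xi\wedge v-\Lambda v)_\Sigma\big|,\qquad v\in\V\otimes\mathbb C .
\end{equation}

\subsection{The initial value of the field strengths}

\begin{corollary}\label{C:data}\textbf{(The data determine $U$)}
Near the origin, pullback is a diffeomorphism from $\M$ onto the manifold $\M_\Sigma:=\{\K_\Sigma=0\}$. Every data set with $(e-f,\omega,R)$ uniformly small is the pullback of a unique small $\M$-valued field $U$ on $\Sigma_0$, and $\ud U_\Sigma=(QU)_\Sigma$.
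\end{corollary}

\begin{proof}
The first assertion follows from Lemma \ref{L:rank}(1) and the inverse function theorem. For a data set, the torsion constraint, the definition of $R$ and the Bianchi identity give $\ud\alpha=Q\alpha$. Then $B=-\ud^2e=0$ and $S'=\ud S=0$ on $\Sigma_0$, so $\alpha$ takes values in $\M_\Sigma$.
\end{proof}

\subsection{Existence of data}

\begin{proposition}\label{P:data}\textbf{(Solutions of the constraints)}
Let $\zeta_0=(h,\omega)$ be a Schwartz solution of the linearization of \eqref{E:constraints}. For small $s$ there are Schwartz data with $(e-f,\omega)=s\zeta_0+O(s^2)$ and $\varepsilon=O(|s|)$.
\end{proposition}

\begin{proof}
Give a form $\Phi$ on $\R^3$ the norm $\|\langle x\rangle^{20}(\Phi,\ud\Phi)\|_{H^{20}}$. The wedge product and $\ud$ are bounded for this norm. Hence the left-hand sides of \eqref{E:constraints} define a polynomial map $\mathscr C=\mathscr C_1+\mathscr C_2$ of $\zeta=(h,\omega)$ between Hilbert spaces, with $\mathscr C_1$ linear and $\mathscr C_2$ vanishing to second order.

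Define $W$ from $\zeta$ as in the second formula of \eqref{E:prolong}. The equation $\mathscr C_1\zeta=(\tau,S_*,V_*,G_*)$ is then equivalent to the following system for $\alpha=(h,\omega,W)$:
\begin{align*}
\K_\Sigma'(0)\alpha&=(S_*,\ \ud S_*-\tau_af^a,\ V_*,\ \ud\tau,\ G_*),\\
\ud\alpha-\Lambda\alpha&=\big(\tau,\ 0,\ \tfrac{m^2}2(\tau^af^b-\tau^bf^a)\big).
\end{align*}
By Lemma \ref{L:rank}(2), this system is solvable at each frequency, so $\mathsf a^+_{n(\xi)}$ provides a solution. This multiplier is bounded together with all its derivatives, and it preserves reality. The second line of the system also bounds $\ud h$ and $\ud\omega$. We obtain a translation-invariant right inverse $\mathscr R$ of $\mathscr C_1$, which is bounded for every polynomial weight and every Sobolev index.

The implicit function theorem solves $\zeta=\zeta_1-\mathscr R\mathscr C_2(\zeta)$ for small $\zeta_1$, with smooth dependence on $\zeta_1$. If $\mathscr C_1\zeta_1=0$, then $\mathscr C(\zeta)=0$. Take $\zeta_1=s\zeta_0$. The solution map commutes with small translations, and the translates of $\zeta_0$ depend smoothly on the translation. Hence all derivatives of $\zeta$ have finite norm. Since $\mathscr C_2$ is at least quadratic, each substitution into the equation doubles the weight. Thus $\zeta$ is Schwartz.
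\end{proof}

\section{The Equations of Variation and the Canonical Stress}\label{S:stress}

Throughout this section we freeze a point $U\in\M$. The principal part of the linearization of \eqref{E:full} is the equation $dv=0$ for a field $v$ with values in $T_U\M$. We construct a positive conserved current for it.

\subsection{The symmetry of the constitutive relation}
We arrange the constraints in pairs:
\[
(X,Y)\in\big\{(S,\widetilde C),\ (S',-V),\ (\widetilde B^a,G_a)_{a=0,\dots,3}\big\}.
\]
Sums without a subscript run over these pairs. Let $u,u'$ be arrays of forms of degrees $(0,0,1)$, one less than those of $U$. Define the four-form
\[
\ell(u,u')=\sum X[u]\,Y[u'] .
\]
It plays the role of the linearized Lagrangian in \cite{Ch,Sp}.

\begin{lemma}\label{L:symmetry}\textbf{(Symmetry)}
For every $U\in\M$, we have $\ell(u,u')=\ell(u',u)$.
\end{lemma}

\begin{proof}
Constant forms belong to $\mathfrak A$. Let $D_u$ be the odd derivation of $\mathfrak A$ with $D_uf=0$ and $D_uU=u$. Apply $D_uD_{u'}$ to a product $XY$ and evaluate at $U$. Since $X(U)=Y(U)=0$, the result is
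\[
(-1)^{\deg X}\big(X[u]\,Y[u']-X[u']\,Y[u]\big).
\]
The degrees of $S$, $S'$ and $\widetilde B^a$ are $2$, $3$ and $3$. Thus \eqref{E:master2} says that $\sum(-1)^{\deg X}XY=0$ in $\mathfrak A$. Applying $D_uD_{u'}$ to this identity proves the lemma.
\end{proof}

\begin{lemma}\label{L:vacuum}\textbf{(The constitutive relation at the vacuum)}
Let $U=0$, let $v\in\V$, and let $u=\iota_Tv$ for a vector $T$. Then
\[
\widetilde C[u]=3m^4\,{*S[u]},\qquad -V[u]=m^2\,{*S'[u]},\qquad G_a[u]=2\,{*\widetilde B_a[u]},\qquad T^a\widetilde B_a[u]=0 .
\]
If all the forms $X[u]$ vanish, then $u=0$.
\end{lemma}

\begin{proof}
Write $u=(\chi^a,\ z^{ab},\ \gamma^{ab}{}_cf^c)$, where $\gamma_{abc}=W_{ab}(T,\partial_c)$. Since $W$ is a Ricci-flat curvature tensor, $\gamma$ is trace-free and $\gamma_{[abc]}=0$. By \eqref{E:linearK},
\[
S[u]=\chi_af^a,\qquad S'[u]=z_{ab}f^af^b,\qquad \widetilde B_a[u]=\gamma_{aqp}f^pf^q=\tfrac12\gamma_{pqa}f^pf^q .
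\]
The last two assertions follow, since $\gamma_{pqa}T^a=0$. For a one-form $\Psi$ and a two-form $\Phi=\frac12\Phi_{pq}f^pf^q$, we compute
\begin{align*}
\Psi\,\widetilde C[u]&=\tfrac{m^4}2\Psi_p\chi^a\delta^{pbcd}_{abcd}\,\vol=3m^4\,\Psi_a\chi^a\,\vol,\\
-\Phi\,V[u]&=\tfrac{m^2}4\Phi_{pq}z^{cd}\delta^{pqab}_{abcd}\,\vol=m^2\,\Phi_{pq}z^{pq}\,\vol,\\
\Phi\,G_a[u]&=\tfrac12\Phi_{pq}\gamma^{cd}{}_r\,\delta^{pqr}_{acd}\,\vol=\Phi_{pq}\gamma^{pq}{}_a\,\vol .
\end{align*}
The last equality uses that $\gamma$ is trace-free. These are the three stated relations.
\end{proof}

\subsection{Energy currents}
The canonical stress of $\ell$, contracted with $\partial_t$, is the three-form
\[
\jmath(u)=\tfrac12\,\iota_t\ell(u,u)-\sum\big(\iota_tX[u]\big)\,Y[u].
\]
Fix a basis $\mathcal T$ of $\R^{1+3}$ consisting of timelike vectors. For $v\in T_U\M$, define the energy current $J$ and the symmetric bilinear forms $A^\mu$ by
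\[
J(v)=\sum_{T\in\mathcal T}\jmath(\iota_Tv)=\tfrac12A^\mu(v,v)\,\iota_{\partial_\mu}\vol .
\]

\begin{proposition}\label{P:stress}\textbf{(Positivity and divergence of the current)}
The forms $A^\mu$ depend smoothly on $U\in\M$. If $r_0$ is small, then $A^0$ is uniformly positive definite. There is a bilinear form $\q(v,\Xi)$, smooth in $U$ and defined for $v\in T_U\M$ and arrays $\Xi$ of degrees $(2,2,3)$, such that
\begin{equation}\label{E:q}
A^\mu(v,w)=\q(v,f^\mu\wedge w)\qquad\text{for all }v,w\in T_U\M .
\end{equation}
\end{proposition}

\begin{proof}
For any form $\Phi$, the pullback of $\frac12\iota_t(\Phi\,{*\Phi})-(\iota_t\Phi)\,{*\Phi}$ is $\frac12|\Phi|^2f^1f^2f^3$. By Lemma \ref{L:vacuum}, at $U=0$ we therefore have
\[
A^0(v,v)=\sum_{T\in\mathcal T}\Big\{3m^4\big|S[\iota_Tv]\big|^2+m^2\big|S'[\iota_Tv]\big|^2+2\eta^{ab}\,\widetilde B_a[\iota_Tv]\cdot\widetilde B_b[\iota_Tv]\Big\},
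\]
where the dot is the Euclidean inner product of two-forms. Since $T^a\widetilde B_a[\iota_Tv]=0$ and $\eta$ is positive definite on $T^\perp$, every term is nonnegative. If the sum vanishes, then $\iota_Tv=0$ for all $T\in\mathcal T$, so $v=0$. Positivity for small $U$ follows by continuity.

Now let $v$ be any smooth function on $\R^{1+3}$ with values in the fixed space $T_U\M$, and let $u=\iota_Tv$. Cartan's formula and Lemma \ref{L:symmetry} give
\[
d\big(\tfrac12\iota_t\ell(u,u)\big)=\tfrac12\partial_t\ell(u,u)=\sum\big(\partial_tX[u]\big)Y[u].
\]
Since $d\iota_tX[u]=\partial_tX[u]-\iota_tdX[u]$, it follows that
\begin{equation}\label{E:divergence}
d\jmath(u)=\sum\Big\{\big(\iota_tdX[u]\big)Y[u]+(-1)^{\deg X-1}\big(\iota_tX[u]\big)\,dY[u]\Big\}.
\end{equation}
Let $P$ be any of the $X$ or $Y$. It vanishes on $\M$, so $P[\partial_Tv]=0$. Therefore
\[
d\big(P[u]\big)=P[du]=P[\partial_Tv-\iota_Tdv]=-P[\iota_Tdv].
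\]
Inserting this in \eqref{E:divergence} and summing over $T$, we obtain $dJ(v)=\q(v,dv)\,\vol$ for a bilinear form $\q$ as stated. On the other hand, $dJ(v)=A^\mu(v,\partial_\mu v)\,\vol$. The values of $v$ and $\partial_\mu v$ at a point are arbitrary elements of $T_U\M$, so \eqref{E:q} follows.
\end{proof}

\section{Local Existence and the Continuation Principle}\label{S:local}

We now use $\q$ to select $35$ of the equations $dU=QU$, and we show that the remaining equations propagate.

\subsection{The reduced equations}
For a field $U=U(y)$ with values in $\M$, the \emph{reduced equations} are
\begin{equation}\label{E:reduced0}
\q(v,dU-QU)=0\qquad\text{for all }v\in T_U\M .
\end{equation}
Identify $T_U\M$ with $\V\cong\R^{35}$ by the differential of $U(y)$. By \eqref{E:q}, the system \eqref{E:reduced0} takes the form
\begin{equation}\label{E:reduced}
A^\mu(y)\,\partial_\mu y=F(y),
\end{equation}
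where the matrices $A^\mu$ are symmetric, $A^0$ is positive definite, and $F(0)=0$. It is thus a quasilinear symmetric hyperbolic system.

\subsection{Preservation of the constraints}

\begin{proposition}\label{P:propagation}\textbf{(The reduced equations imply the full equations)}
Let $r_0$ be small, and let $y\in C^1([0,t_*];H^\infty)$ solve \eqref{E:reduced}. If $(dU-QU)_\Sigma=0$ at $t=0$, then $dU=QU$ on $[0,t_*]\times\R^3$.
\end{proposition}

\begin{proof}
Write $\Xi=dU-QU=\theta+dt\,\sigma$, where $\theta$ and $\sigma$ are spatial. In this proof, constants may depend on the solution.

\emph{Step 1: $\sigma$ is determined by $\theta$.}
Both $\K$ and $Q\K$ vanish on $\M$, by Lemma \ref{L:identities}. So \eqref{E:chain} and \eqref{E:reduced0} give
\begin{equation}\label{E:algebraic}
\K[\Xi]=0,\qquad \q(\cdot,\Xi)=0 .
\end{equation}
In particular,
\[
\K_\Sigma'\sigma=-\iota_t\K[\theta],\qquad \q(\cdot,dt\,\sigma)=-\q(\cdot,\theta).
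\]
These are $13+35$ linear equations for the $48$ components of $\sigma$. Suppose that their right-hand sides vanish. By Corollary \ref{C:data}, $\sigma=w_\Sigma$ for some $w\in T_U\M$. Then $A^0(\cdot,w)=\q(\cdot,dt\,\sigma)=0$, so $w=0$. The linear system is therefore invertible. Hence every solution of \eqref{E:algebraic} satisfies $\sigma=\Theta\theta$, for a matrix $\Theta$ that is smooth in $U$.

\emph{Step 2: the equations for $\theta$.}
By \eqref{E:Qrelations}, $Q^2U$ vanishes on $\M$. So \eqref{E:chain} gives $d\Xi=-(QU)[\Xi]$. Let $\theta_h$ be the $h$-component of $\theta$. Splitting $d\Xi$ and using $S[\Xi]=0$, we find
\begin{equation}\label{E:theta}
\partial_t\theta=\ud(\Theta\theta)+O(|\theta|),\qquad \ud\theta=O(|\theta|),\qquad \theta_h^af_a=0\ \text{ on each slice}.
\end{equation}

\emph{Step 3: a symmetrizer.}
For $\xi\ne0$, let $\mathcal R_\xi$ be the space of spatial arrays $\theta$ with $\xi\wedge\theta=0$ and $(\theta_h^af_a)_\Sigma=0$. Its dimension is $8+12+6-1=25$. Define
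\[
\mathsf c(\xi):T_U\M\to\mathcal R_\xi,\qquad \mathsf c(\xi)w=\xi\wedge w_\Sigma .
\]
At $U=0$, the kernel of this map has dimension ten, by Lemma \ref{L:rank} with $n_0=0$. Hence the map is onto. By compactness of the unit sphere, it is onto for all $\xi\neq0$ and all small $U$.

Let $\mathsf H=-(A^0)^{-1}\xi_jA^j$ and $\mathsf B\theta=\xi\wedge\Theta\theta$. For $w\in T_U\M$, the array $dt\wedge\mathsf Hw+\xi\wedge w$ satisfies \eqref{E:algebraic}, by \eqref{E:q}. Step 1 gives
\[
(\mathsf Hw)_\Sigma-\xi\wedge\iota_tw=\Theta\,\mathsf c(\xi)w .
\]
Taking the wedge product with $\xi$, we obtain $\mathsf c\,\mathsf H=\mathsf B\,\mathsf c$. Thus $\mathsf H$ preserves $\ker\mathsf c$. Being self-adjoint for $A^0$, it also preserves the $A^0$-orthogonal complement of $\ker\mathsf c$. The map $\mathsf c$ identifies this complement with $\mathcal R_\xi$, and it carries $A^0$ to an inner product on $\mathcal R_\xi$ for which $\mathsf B$ is self-adjoint.

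Let $\pi(\xi)$ be the Euclidean projection onto $\mathcal R_\xi$. Take the orthogonal sum of this inner product with the Euclidean one on $\ker\pi(\xi)$. The result is a symmetrizer for $\mathsf B\pi$. It is smooth in $(U,\xi)$ and homogeneous of degree zero in $\xi$.

\emph{Step 4: conclusion.}
Cut off $\pi$ near $\xi=0$. The conditions defining $\mathcal R_\xi$ have constant rank. Hence the last two relations in \eqref{E:theta} give
\[
\|(1-\pi(D))\theta\|_{H^1}\lesssim\|\ud\theta\|+\|\theta\|\lesssim\|\theta\| .
\]
The first relation then gives $\|\partial_t\theta-i(\mathsf B\pi)(t,x,D)\theta\|\lesssim\|\theta\|$. By Proposition \ref{A:uniqueness}, $\theta=0$. By Step 1, $\sigma=0$.
\end{proof}

\begin{corollary}\label{C:local}\textbf{(Local existence and the continuation principle)}
Schwartz data with $\varepsilon$ small give rise to a unique solution $U=U(y)$ of \eqref{E:full} that is continuous in time with values in $H^\infty$, on a maximal interval around $t=0$. It is smooth in time with values in the Schwartz space. It extends past any finite time up to which $|y|\le r_0/2$ and $|\partial y|$ is bounded.
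\end{corollary}

\begin{proof}
Combine Corollary \ref{C:data}, Proposition \ref{A:kato} and Proposition \ref{P:propagation}, whose proof applies in both time directions. Uniqueness holds because every $\M$-valued solution of \eqref{E:full} solves \eqref{E:reduced}.
\end{proof}

\section{Energy Estimates}\label{S:energy}

From now on $y$ is a solution given by Corollary \ref{C:local}. We show that its energy can grow only through cubic terms. Define
\[
\E(t)=\sum_{|I|\le18}\big(\|y_I(t)\|^2+\|\partial y_I(t)\|^2\big),\qquad \D(t)=\sum_{|I|\le10}\|y_I(t)\|_{L^\infty},
\]
and assume that $\D\le r_0/2$.

We assign order $|J|$ to $y_J$ and order $|J|+1$ to $\partial y_J$. An \emph{error term} is a finite sum of terms of the following kind: a smooth function of $y$ times a product of at least two factors $y_J$ or $\partial y_J$, with each $|J|\le18$ and total order at most $20$. In such a product, all but one of the factors have order at most $10$. Hence error terms are $O(\D\E^{1/2})$ in $L^2$.

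\begin{lemma}\label{L:commuted}\textbf{(The commuted equations)}
Let $|I|\le18$, and let $v$ be $y_I$ or $\partial_\nu y_I$. Then
\[
A^\mu(y)\partial_\mu v-F'(0)v\qquad\text{and}\qquad dy_I-\Lambda y_I
\]
are error terms.
\end{lemma}

\begin{proof}
The reduced equations are not Lorentz covariant, but \eqref{E:full} and the projection $U\mapsto y$ are. Hence, near any given point, the transform of $y$ by a Poincar\'e transformation close to the identity again solves \eqref{E:reduced}. Apply this to a product of one-parameter groups, one for each entry of $I$, and differentiate once in each parameter.

By the chain rule, $A^\mu(y)\partial_\mu y_I-F'(0)y_I$ is a sum of products of at least two factors, with smooth coefficients. The total order is at most $|I|+1$, and each factor has order at most $|I|$. Applying $\partial_\nu$ gives the assertion for $v=\partial_\nu y_I$. For the last assertion, apply $\Lie^I$ to \eqref{E:yfirst}; this operator commutes with $d$ and $\Lambda$.
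\end{proof}

For $v\in\V\otimes\mathbb C$, set
\[
\Gamma(v)=\mathrm{Re}\,\big(\bar v\cdot F'(0)v\big),\qquad \mathsf L(\xi)=A^0(0)^{-1}\big(F'(0)-i\xi_jA^j(0)\big).
\]

\begin{lemma}\label{L:mass}\textbf{(Cancellation of the mass terms)}
The Hermitian form $\Gamma_\xi(v)=\Gamma(\mathsf L(\xi)v)+(m^2+|\xi|^2)\Gamma(v)$ satisfies
\[
|\Gamma_\xi(v)|\lesssim\langle\xi\rangle\,|v|\,\big|(i\xi\wedge v-\Lambda v)_\Sigma\big| .
\]
\end{lemma}

\begin{proof}
A plane wave solves the linearization of \eqref{E:reduced0}, so $\hat v'=\mathsf L(\xi)\hat v$. With $A^0=A^0(0)$ extended as a Hermitian form, it follows that
\[
\frac d{dt}\Big\{A^0(\hat v',\hat v')+(m^2+|\xi|^2)A^0(\hat v,\hat v)\Big\}=2\,\Gamma_\xi(\hat v).
\]
By Lemma \ref{L:linear} we also have $\hat v''=-(m^2+|\xi|^2)\hat v$, so the left-hand side vanishes. Thus $\Gamma_\xi$ vanishes on $K_\xi$. Its norm is $O(\langle\xi\rangle^2)$, and therefore $|\Gamma_\xi(v)|\lesssim\langle\xi\rangle^2|v|\,\mathrm{dist}(v,K_\xi)$. Now use \eqref{E:distance}.
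\end{proof}

\begin{proposition}\label{P:energy}\textbf{(The energy inequality)}
If $\D\le r_0/2$ on $[0,t]$, then
\[
\E(t)\le c\,\E(0)\exp\Big(c\int_0^t\D(\tau)\,d\tau\Big),
\]
where $c$ depends only on the $b_n$.
\end{proposition}

\begin{proof}
Let
\[
\widetilde\E=\sum_{|I|\le18}\int_{\R^3}\Big\{\sum_{\nu=0}^3A^0(y)(\partial_\nu y_I,\partial_\nu y_I)+m^2A^0(y)(y_I,y_I)\Big\}\,dx .
\]
By Proposition \ref{P:stress}, $\widetilde\E\approx\E$. The matrices $A^\mu$ are symmetric, and $|\partial(A^\mu(y))|\lesssim\D$. Hence Lemma \ref{L:commuted} and integration by parts give
\[
\frac{d\widetilde\E}{dt}=2\sum_{|I|\le18}\int_{\R^3}\Big\{\sum_{\nu=0}^3\Gamma(\partial_\nu y_I)+m^2\Gamma(y_I)\Big\}\,dx+O(\D\E).
\]
The same lemma gives $\|\partial_ty_I-\mathsf L(D)y_I\|\lesssim\D\E^{1/2}$. By Plancherel's theorem, each integral above equals $\int\Gamma_\xi(\hat y_I)\,d\xi+O(\D\E)$. By Lemmas \ref{L:mass} and \ref{L:commuted},
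\[
\Big|\int\Gamma_\xi(\hat y_I)\,d\xi\Big|\lesssim\|y_I\|_{H^1}\,\|dy_I-\Lambda y_I\|\lesssim\D\E .
\]
Gronwall's lemma completes the proof.
\end{proof}

\section{The Bootstrap Assumption and Pointwise Decay Estimates}\label{S:decay}

We now combine the energy inequality with \eqref{E:KG}. Let
\[
\W(t)=\sup_{0\le\tau\le t}\ \sum_{|I|\le10}\big\|(1+\tau+|x|)^{3/2}\,y_I(\tau)\big\|_{L^\infty} .
\]
Since the solution is Schwartz, $\W$ is finite and continuous on the interval of existence.

By Corollary \ref{C:data}, $y|_{t=0}$ is a smooth pointwise function of $(e-f,\omega,R)$ that vanishes at the origin. Equation \eqref{E:reduced} expresses time derivatives through spatial ones. The Sobolev embedding and the product rule therefore give
\begin{equation}\label{E:initial}
\sum_{|\beta|\le20}\big\|\langle x\rangle^{20}\partial^\beta y(0)\big\|\lesssim\varepsilon,
\quad\text{and so}\quad
\E(0)^{1/2}+\W(0)+\sum_{|I|\le15}\big\|\langle x\rangle^2y_I(0)\big\|\lesssim\varepsilon .
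\end{equation}

\begin{proposition}\label{P:bootstrap}\textbf{(Improvement of the bootstrap assumption)}
If $\varepsilon$ is small and $\W(t)\le\varepsilon^{1/2}$, then
\[
\sup_{[0,t]}\E^{1/2}+\W(t)\lesssim\varepsilon,
\]
with a constant independent of $t$.
\end{proposition}

\begin{proof}
For $\tau\le t$ we have $\D(\tau)\le\varepsilon^{1/2}(1+\tau)^{-3/2}$. Proposition \ref{P:energy} and \eqref{E:initial} give $\E\lesssim\varepsilon^2$ on $[0,t]$.

Let $|I|\le14$. By \eqref{E:KG}, $(\Box-m^2)y_I$ is a sum of products of at least two factors $y_J$, with smooth coefficients and total order at most $18$. All but one of the factors have order at most $9$. Hence
\begin{equation}\label{E:source}
\big\|(1+\tau+|x|)^{3/2}(\Box-m^2)y_I(\tau)\big\|\lesssim\W(t)\,\E(\tau)^{1/2}\lesssim\varepsilon\,\W(t).
\end{equation}
Apply \eqref{E:georgiev} to the components of $y_I$ with $|I|\le10$. By \eqref{E:initial} and \eqref{E:source}, we obtain $\W(t)\lesssim\varepsilon+\varepsilon\,\W(t)\lesssim\varepsilon$.
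\end{proof}

\section{Global Existence and Stability}\label{S:global}

We can now state and prove the main theorem.

\begin{theorem}\label{T:main}\textbf{(Global stability of Minkowski spacetime in dRGT massive gravity)}
Let $b_0,\dots,b_3$ satisfy \eqref{E:parameters}. There are constants $\varepsilon_0,c>0$ with the following property. Every Schwartz solution of the constraints \eqref{E:constraints} whose size \eqref{E:size} satisfies $\varepsilon\le\varepsilon_0$ is induced by a smooth solution of \eqref{E:dRGT} on $\R^{1+3}$ for which the following hold.
\begin{enumerate}
\item For all $(t,x)$, the array $U=(h,\omega,W)$ satisfies
\[
\sum_{|I|\le18}\big(\|\Lie^IU(t)\|+\|\partial\Lie^IU(t)\|\big)\le c\,\varepsilon,\qquad
\sum_{|I|\le10}|\Lie^IU(t,x)|\le\frac{c\,\varepsilon}{(1+|t|+|x|)^{3/2}} .
\]
\item The spacetime $(\R^{1+3},g)$ is globally hyperbolic, and all of its geodesics are complete.
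\item There are solutions $h_\pm$ of the Fierz--Pauli system \eqref{E:FP} such that, for $\pm t\ge0$,
\[
\|(h-h_\pm)(t)\|_{H^{15}}+\|\partial_t(h-h_\pm)(t)\|_{H^{14}}\le c\,\varepsilon^2(1+|t|)^{-1/2}.
\]
\end{enumerate}
The solution is unique among smooth solutions with these data for which $U$ is continuous in time with values in $H^\infty$ and $\|U(0)\|_{L^\infty}$ is sufficiently small.
\end{theorem}

\begin{proof}
The system \eqref{E:dRGT} is invariant under time reflection, so it suffices to prove the estimates for $t\ge0$.

\emph{Existence and decay.}
Let $y$ be the maximal solution of Corollary \ref{C:local}. By \eqref{E:initial}, $\W(0)<\varepsilon^{1/2}$ when $\varepsilon>0$ is small. By Proposition \ref{P:bootstrap} and continuity, $\E^{1/2}+\W\lesssim\varepsilon$ on the whole forward interval of existence. The continuation principle shows that this interval is $[0,\infty)$. By Lemma \ref{L:firstorder}, $U=y+\psi(y)$ defines a solution of \eqref{E:dRGT}, and (1) follows from the bounds for $y$.

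\emph{Uniqueness.}
Another solution in the stated class agrees with ours at $t=0$, by Corollary \ref{C:data}. The set of times at which the two agree is closed, and it is open by local uniqueness.

\emph{Completeness.}
Since $g$ is uniformly close to $\eta$, the slices $\{t=\mathrm{const}\}$ are Cauchy hypersurfaces. By (1), the Christoffel symbols at a point $\mathbf x\in\R^4$ are $O(\varepsilon(1+|\mathbf x|)^{-3/2})$. Let $\mathbf x(\lambda)$ be a geodesic whose initial velocity $\mathbf v$ has Euclidean length one. As long as $|\dot{\mathbf x}-\mathbf v|\le\frac12$, the Euclidean product $s=\mathbf x\cdot\mathbf v$ increases at a rate of at least $\frac12$. The geodesic equation then gives
\[
|\dot{\mathbf x}-\mathbf v|\lesssim\varepsilon\int_\R(1+|s|)^{-3/2}\,ds\lesssim\varepsilon .
\]
By continuity this bound holds along the entire geodesic, which is therefore complete.

\emph{Scattering.}
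By \eqref{E:source}, $\|(\Box-m^2)y(t)\|_{H^{14}}\lesssim\varepsilon^2(1+t)^{-3/2}$. Duhamel's formula yields a $\V$-valued solution $y_+$ of $(\Box-m^2)y_+=0$ with
\[
\|(y-y_+)(t)\|_{H^{15}}+\|\partial_t(y-y_+)(t)\|_{H^{14}}\lesssim\varepsilon^2(1+t)^{-1/2}.
\]
The components of $dy_+-\Lambda y_+$ also solve the Klein--Gordon equation. By the last estimate and \eqref{E:yfirst}, their conserved energy tends to zero, so they vanish. By Lemma \ref{L:linear}, the first component $h_+$ of $y_+$ solves \eqref{E:FP}. Finally, $U-y=\psi(y)$ is $O(\varepsilon^2(1+t)^{-3/2})$ in the same norm. This proves (3).
\end{proof}

\appendix

\section{Quoted Results}\label{A:tools}

\begin{proposition}\label{A:kato}\textbf{(Symmetric hyperbolic systems \cite{Ka}, \cite[Chapter 2]{Ma})}
Let $A^\mu(y)$ and $F(y)$ be smooth on the ball $\{|y|<r_0\}$, with $A^\mu$ symmetric, $A^0$ positive definite and $F(0)=0$. Data in $H^\infty$ with values in a compact subset of the ball give rise to a unique solution $y\in C^1_tH^\infty$ of $A^\mu(y)\partial_\mu y=F(y)$ on a maximal open interval. The solution extends past any finite time up to which $y$ stays in a compact subset of the ball and $\partial y$ is bounded.
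\end{proposition}

If the data are Schwartz, then so is the solution. Indeed, for each $k$ the functions $\langle x\rangle^k\partial^\beta y$, $|\beta|\le k$, solve a linear symmetric hyperbolic system whose coefficients are bounded on compact time intervals. One applies the energy estimate with truncated weights and then removes the truncation.

\begin{proposition}\label{A:uniqueness}\textbf{(Uniqueness for symmetrizable systems \cite[Chapter IV]{Ta})}
Let $\mathsf b(t,x,\xi)$ and $\mathsf s(t,x,\xi)$ be matrix symbols that depend smoothly on $t\in[0,t_*]$, with values in $S^1_{1,0}$ and $S^0_{1,0}$ respectively. Suppose that, for $|\xi|\ge1$, the matrix $\mathsf s$ is Hermitian and uniformly positive definite and $\mathsf s\mathsf b$ is Hermitian. If $\theta\in C^1([0,t_*];H^\infty)$ satisfies $\theta(0)=0$ and $\|\partial_t\theta-i\,\mathsf b(t,x,D)\theta\|\lesssim\|\theta\|$, then $\theta=0$.
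\end{proposition}

\begin{proposition}\textbf{(Georgiev's inequality \cite[Theorem 1]{Ge}; see also \cite{Kat})}
Let $m>0$, and let $(\chi_k)_{k\ge0}$ be a dyadic partition of unity on $[0,\infty)$. For smooth $\phi$ that is Schwartz in $x\in\R^3$, and for $t\ge0$,
\begin{align*}
(1+t+|x|)^{3/2}|\phi(t,x)|\lesssim{}&\sum_{k\ge0}\sum_{|I|\le4}\sup_{0\le\tau\le t}\chi_k(\tau)\big\|(1+\tau+|\cdot|)Z^I(\Box-m^2)\phi(\tau)\big\|\\
&+\sum_{k\ge0}\sum_{|I|\le5}\big\|\langle\cdot\rangle^{3/2}\chi_k(|\cdot|)Z^I\phi(0)\big\| .
\end{align*}
\end{proposition}

Summing geometric series in $k$ gives the form used in Section \ref{S:decay}:
\begin{equation}\label{E:georgiev}
\begin{aligned}
(1+t+|x|)^{3/2}|\phi(t,x)|\lesssim{}&\sum_{|I|\le4}\sup_{0\le\tau\le t}\big\|(1+\tau+|\cdot|)^{3/2}Z^I(\Box-m^2)\phi(\tau)\big\|\\
&+\sum_{|I|\le5}\big\|\langle\cdot\rangle^2Z^I\phi(0)\big\| .
\end{aligned}
\end{equation}

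\end{document}
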